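\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Nm}{{\mathrm N}}
\newcommand{\tN}{\widetilde N}
\newcommand{\tW}{\widetilde W}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\coker}{\operatorname{coker}}

\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

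\begin{document}

\title{Leopoldt's Conjecture for Almost All $p$-Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Leopoldt \cite{Leo} asked in 1962 whether the $p$-adic regulator of an
abelian number field can vanish. His conjecture, as it is now understood,
says that for every number field $L$ the map from
$\Q_p\otimes\mathcal O_L^\times$ to the tensor product of $\Q_p$ with the
principal units above $p$ is injective. The dimension $\delta(L)$ of the
kernel is called the Leopoldt defect. Ax \cite{Ax} and Brumer \cite{Bru}
proved that $\delta(L)=0$ if $L$ is abelian over $\Q$ or over an imaginary
quadratic field. Waldschmidt \cite{Wal} bounded $\delta(L)$ by half the
unit rank, and Maksoud \cite{Mak} gave a relative version of this bound.
Emsalem, Kisilevsky and Wales \cite{EKW} and Laurent \cite{Lau} settled
certain totally imaginary normal fields.

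As Ferri and Johnston \cite{FJ} point out, for odd $p$ none of these results
reaches a totally real non-abelian normal extension of $\Q$. By means of
explicit units they found infinite families of totally real fields, with
group $S_3$ or dihedral of order $8$, that satisfy the conjecture at
given primes.

The algebraic approach to the conjecture goes up along $p$-extensions; see
Miki \cite{Mik}, Movahhedi and Nguyen Quang Do \cite{MN}, and Jaulent and
Nguyen Quang Do \cite{JN}. It needs strong restrictions on the ramification.
In a $p$-extension of totally real $p$-rational fields, for example, at most
one prime not dividing $p$ can ramify (see \cite[\S 6]{BL}). Over $\Q$ this
leaves only groups with at most two generators, and only a thin set of fields.

Extensions with many ramified primes are the subject of Smith's work
\cite{Smi}, which determines the distribution of $p^\infty$-Selmer groups in
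the degree $p$ twists of a fixed Galois module, under suitable hypotheses.
In method this is the closest earlier work. The extensions with a given
non-abelian group, however, are not twists of one fixed field. Koymans and
Pagano \cite{KP1,KP2} have parametrized nilpotent extensions by their
ramified primes, and have obtained upper bounds and, for special groups,
asymptotic formulas.

In this article we prove Leopoldt's conjecture at $p$ for almost all
$G$-extensions of $\Q$, for every odd prime $p$ and every finite $p$-group
$G$. All these fields are totally real. They are ordered, as in \cite{Woo},
by the product of the ramified primes. More generally, let $F$ be any number
field not containing $\mu_p$, and let $F_\infty$ be its cyclotomic
$\Z_p$-extension. We show that $\delta(L)=\delta(L\cap F_\infty)$ for $100\%$
of the $G$-extensions $L/F$ (Theorem \ref{T1}). As far as we know, not even a
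positive proportion had been obtained for any non-abelian group of odd order.

The proof uses no transcendence theory. If the defect grows in $L$, then $L$
lies in an infinite extension whose group has many automorphisms. We count
the extensions belonging to the finite quotients of such a group precisely
enough to see that few $L$ can be involved. The count has the shape predicted
by the Malle--Bhargava heuristics, and we prove it in full because we need its
leading constant. It rests on Koch's presentation \cite{Koc} of Galois groups
of $p$-extensions. Viewing such presentations as random is an idea of Boston
and Ellenberg \cite{BE}. Grouping primes into boxes and comparing the vertices
of a cube is taken from \cite{Smi}, and Lemma \ref{Lcomm} is modelled on
Milnor's treatment of Brunnian links \cite{Mil}.

\section{Preliminaries}

Throughout, $F$ is a number field of signature $(r_1,r_2)$ and $p$ is a prime
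with $\mu_p\not\subset F$; in particular $p$ is odd. We write $G_F$ for the
absolute Galois group, $\kappa:G_F\to\Z_p^\times$ for the cyclotomic
character, and $F_k$ for the layers of $F_\infty/F$. Homomorphisms and
cocycles are continuous, and subgroups are closed.

For a finite prime $v$, let $D_v$ be the maximal pro-$p$ quotient of
$G_{F_v}$. It has $n_v=1+\iota_v+[F_v:\Q_p]$ generators, where $\iota_v=1$ if
$\mu_p\subset F_v$ and $\iota_v=0$ otherwise, and where $[F_v:\Q_p]$ means $0$
if $v\nmid p$. A prime $\fq\nmid p$ can ramify in a $p$-extension only if
$\Nm\fq\equiv1\bmod p$. For such a prime we choose a place of $\overline F$
above it, a Frobenius element $\sigma_\fq$, and an inertia element $\tau_\fq$
whose tame character is a fixed generator of $\Z_p(1)$, the same for all
$\fq$. Then $D_\fq$ is generated by $\sigma_\fq$ and $\tau_\fq$ with the
single relation $\sigma_\fq\tau_\fq\sigma_\fq^{-1}=\tau_\fq^{\Nm\fq}$.

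Let $T$ be a finite set of finite primes containing those above $p$, and let
$A$ be a finite $G_F$-module of $p$-power order unramified outside $T$. Put
$A^*=\Hom(A,\mu_{p^\infty})$. Let $H^1_T(A)\subseteq H^1(F,A)$ consist of the
classes unramified outside $T$, and let $H^1_{T,0}(A)$ consist of those that
are moreover trivial at each $v\in T$. We need two standard consequences of
Poitou--Tate duality \cite[(8.6.10), (8.7.9)]{NSW}.

\begin{prop}\label{Pdual}
\begin{enumerate}
\item We have
$$\frac{|H^1_T(A^*)|}{|H^1_{T,0}(A)|}=\frac{|H^0(F,A^*)|}{|H^0(F,A)|}
  \prod_{v\in T\text{ or }v\mid\infty}|H^0(F_v,A)|.$$
\item Let $\fq\ne\fq'$ be primes outside $T$ of norm $\equiv1\bmod p$, and
let $a\in A$ satisfy $\sigma_\fq a=\Nm\fq\cdot a$ and
$\sigma_{\fq'}a=\Nm\fq'\cdot a$. There is a class in
$H^1_{T\cup\{\fq,\fq'\}}(A)$ that is trivial at each $v\in T$ and takes the
values $a$ and $-a$ on $\tau_\fq$ and $\tau_{\fq'}$ if and only if
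$\lambda(\sigma_\fq)(a)=\lambda(\sigma_{\fq'})(a)$ for all
$\lambda\in H^1_T(A^*)$.
\end{enumerate}
\end{prop}

By Chebotarev's theorem we can fix a finite set $\Sigma$ of finite primes,
containing those above $p$, with $H^1_{\Sigma,0}(\mu_p)=0$. Let $\cP$ be the
set of primes $\fq\notin\Sigma$ with $\Nm\fq\equiv1\bmod p$. For finite
$S\subset\cP$, let $F(S)$ be the maximal pro-$p$ extension of $F$ unramified
outside $\Sigma\cup S$, and put $\cG_S=\Gal(F(S)/F)$. Prop.~\ref{Pdual}(1)
with $A=\mu_p$ shows that $\cG_S$ has $d+|S|$ generators, where
$d=1+r_2+\sum_{v\in\Sigma}\iota_v$. We note that
\begin{equation}\label{Ed}
\sum_{v\in\Sigma}(n_v-1)=d+r_1+r_2-1.
\end{equation}

Choose $\gamma_1,\dots,\gamma_d\in G_F$ generating $\cG_\varnothing$. For
$v\in\Sigma$ choose elements $\sigma_{v,1},\dots,\sigma_{v,n_v}$ of a
decomposition group that generate $D_v$. Let $\cF_S$ be the free pro-$p$ group
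on $x_1,\dots,x_d$ and the $x_\fq$ with $\fq\in S$. Then $x_i\mapsto\gamma_i$,
$x_\fq\mapsto\tau_\fq$ defines a surjection $\pi_S:\cF_S\to\cG_S$, whose kernel
we call $R_S$. Let $\cJ_S$ be the union of $S$ and the set of pairs $(v,i)$
with $v\in\Sigma$ and $i\le n_v$. For $s\in\cJ_S$, let $v(s)$ be the underlying
prime, and let $y_s\in\cF_S$ be a preimage of $\sigma_s$. The next result is
Koch's \cite[Ch.~11]{Koc}; the proof is the twisting argument of Scholz and
Reichardt.

\begin{prop}\label{PKoch}
A homomorphism $f$ from $\cF_S$ to a finite $p$-group $H$ factors through
$\cG_S$ if and only if $\sigma_{v,i}\mapsto f(y_{v,i})$ defines a homomorphism
$D_v\to H$ for each $v\in\Sigma$, and
$f(y_\fq)f(x_\fq)f(y_\fq)^{-1}=f(x_\fq)^{\Nm\fq}$ for each $\fq\in S$.
\end{prop}

\begin{proof}
Necessity is clear. Conversely, let $C\subseteq H$ be central of order $p$.
By induction, $f\bmod C$ comes from a homomorphism $G_F\to H/C$. This lifts
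to $H$ locally everywhere: at $\Sigma\cup S$ by hypothesis, and elsewhere
because it is unramified. As $H^2(F,\Z/p)$ injects into the sum of the local
groups, there is a global lift. By the formula for the number of generators,
a character of order $p$ can be given arbitrary values on the $\gamma_i$ and
on the $\tau_\fq$ in any finite subset of $\cP$, and be unramified at the
other primes outside $\Sigma$. Twisting by such a character, we make the lift
unramified outside $\Sigma\cup S$ and equal to $f$ on the generators.
\end{proof}

Next let $\cF$ be a free pro-$p$ group of finite rank, and let $x_j$
$(j\in J)$ be some of its free generators; we call the others \emph{fixed}.
Let $\cX_j$ be the normal closure of $x_j$. For $y\in\cF$ and $U\subseteq J$,
let $y^U$ be the result of setting $x_j=1$ for all $j\in J\setminus U$. Choose
a total order on the subsets of $J$ that refines inclusion, and define $y_U$
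recursively by the ordered product $y^U=\prod_{U'\subseteq U}y_{U'}$.

\begin{lemma}\label{Lcomm}
Let $f:\cF\to G$ be a homomorphism to a finite $p$-group, and suppose that the
$f(x_j)$ lie in a normal subgroup with lower central series
$N_1\supseteq N_2\supseteq\cdots$. Let $\varnothing\neq U\subseteq J$.
\begin{enumerate}
\item $f(y_U)\in N_{|U|}$.
\item If $j\in U$, then $f(y_U)\bmod N_{|U|+1}$ depends only on
$y\bmod[\cX_j,\cX_j]$.
\item If $w$ is an iterated commutator of conjugates of the $x_j$ $(j\in U)$
by words in the fixed generators, each $j$ occurring once, then
$(yw)_U=y_Uw$.
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on $|U|$, setting $x_j=1$ for any $j\in U$ kills $y_U$. Let $\cY$
be the free pro-$p$ group on symbols $x_{j,g}$ $(j\in J,\ g\in G)$, with $G$
acting on the second index. Then $f$ factors through the map
$\cF\to\cY\rtimes G$ that sends $x_j$ to $x_{j,1}$ and a fixed generator $z$
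to $f(z)$, and $\cY$ is mapped into $N_1$. Under the Magnus embedding
$x_{j,g}\mapsto1+X_{j,g}$ into non-commutative power series over $\Z_p$, the
$k$th term of the lower central series of $\cY$ consists of the elements
congruent to $1$ modulo terms of degree $\ge k$. Every nonconstant monomial in
the expansion of $y_U$ involves each $j\in U$, which gives (1). If
$y\equiv y'\bmod[\cX_j,\cX_j]$, then $y_U^{-1}y'_U\in[\cX_j,\cX_j]$, so its
monomials moreover involve $j$ twice. This gives (2). Finally (3) holds since
$w^U=w$ and $w^{U'}=1$ for $U'\subsetneq U$.
\end{proof}

Our main analytic tool is the following case of a theorem of Lemke Oliver and
Smith \cite[Thm.~1.9]{LS}. Here $\Delta_K$ is the absolute value of the
discriminant of $K$.

\begin{prop}\label{PLS}
Let $D\ge2$ and $0<\epsilon<1$. There is a $c>0$ such that all but
$O(\Delta^{2\epsilon})$ of the nontrivial normal extensions $K/F$ with
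$[K:F]\le D$ and $\Delta_K\le\Delta$ satisfy
$$\Big|\sum_{\Nm\fq\le x}\chi(\fq)\Big|\le x\exp(-c\sqrt{\log x}\,)$$
for all faithful irreducible characters $\chi$ of $\Gal(K/F)$ and all
$x\ge(\log\Delta_K)^{2+D/(2\epsilon)}$.
\end{prop}

\section{Distribution of Frobenius Elements}

In this section $G$ is a fixed finite $p$-group, and constants may depend on
$F$, $\Sigma$ and $G$. For large $X$ we put
$$\ell=\log\log X,\qquad Z=\exp(\ell^6),\qquad\eta=\exp(-\ell^2).$$
A quantity is \emph{negligible} if it is $O((\log X)^{-B})$ for every $B$. Two
probability distributions are \emph{close} if their total variation distance
is negligible. A negligible quantity stays so when multiplied by $C^\ell$, or
when raised to a fixed positive power.

\subsection*{Boxes}
Fix a sufficiently large constant $D$ and a sufficiently small $c>0$. Let
$K/F$ be a nontrivial normal extension of degree $\le D$ contained in a
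$p$-extension of $F(\mu_p)$, and let $\fd$ be the product of the primes outside
$\Sigma$ that ramify in $K$. We call $\fd$ \emph{exceptional} if
$\Nm\fd\le X^2$ and if, for some such $K$, some faithful irreducible $\chi$
and some $x\in[Z,2X]$, the bound
\begin{equation}\label{Echi}
\Big|\sum_{\Nm\fq\le x}\chi(\fq)\Big|\le x\exp(-c\ell^3)
\end{equation}
fails. We write $\omega(\fd)$ for the number of prime factors of $\fd$.

\begin{lemma}\label{Lexc}
The sum of $2^{\omega(\fd)}\Nm\fd^{-3/4}$ over the exceptional $\fd$ is
$O(\exp(-c'\ell^3))$ for some $c'>0$.
\end{lemma}

\begin{proof}
We have $\Delta_K\ll\Nm\fd^D$. By Prop.~\ref{PLS} with $\epsilon=1/(4D)$, there
are $O(Y^{1/2})$ exceptional ideals of norm $\le Y$. It remains to see that
they all satisfy $\log\Nm\fd\gg\ell^3$. For
$\log x\ge10[K:\Q](\log\Delta_K)^2$, Lagarias and Odlyzko \cite[Thm.~1.3]{LO}
give Chebotarev's theorem with error
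$O(x^\beta+x\exp(-c''\sqrt{\log x}\,))$, where $\beta$ is a possible simple real
zero of $\zeta_K$. By Stark \cite[Thm.~3]{Sta}, $\beta$ is a zero of the zeta
function of $F$ or of a quadratic extension of $F$ in $K$. That field lies in
$F(\mu_p)$, so $\beta$ is bounded away from $1$. Hence \eqref{Echi} holds
whenever $\log\Delta_K$ is less than a small multiple of $\ell^3$.
\end{proof}

Primes of norm $>Z$ are \emph{large}, the others \emph{small}. A \emph{cell}
is the set $I$ of primes in $\cP$ with norm in an interval $(x,x(1+\eta)]$,
where $x=Z(1+\eta)^i$ and $i\ge0$. By the prime ideal theorem for $F(\mu_p)$,
$|I|\asymp\eta x/\log x$. A \emph{box} is a set
$$B=\{\fn_0\fq_1\cdots\fq_t:\ \fq_i\in I_i\},$$
where $\fn_0$ is a squarefree product of small primes of $\cP$ and the $I_i$
are distinct cells. Fix a large constant $C_1$. We call $B$ \emph{good} if its
elements have norm $\le X$ and at most $C_1\ell$ prime factors, and if for
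independent uniform $\fn,\fn'\in B$ the probability that $\fn\fn'$ has an
exceptional divisor is at most $\eta$. From now on $\fn$ denotes a squarefree
product of primes of $\cP$.

\begin{lemma}\label{Lbox}
The sum of $|G|^{\omega(\fn)}$ over the $\fn$ of norm $\le X$ that lie in no
good box is $O(X/\log X)$.
\end{lemma}

\begin{proof}
The $\fn$ with $\omega(\fn)>C_1\ell$ contribute at most
$2^{-C_1\ell}\sum(2|G|)^{\omega(\fn)}$, which is small enough if $C_1$ is
large. Among the others it suffices to show that a negligible proportion lie
in no good box. There are $O(\eta X\log X)$ with two factors in one cell. If
the box of $\fn$ contains an ideal of norm $>X$, then
$\Nm\fn>X(1+\eta)^{-C_1\ell}$, which is also rare enough. Finally, write an
exceptional divisor of $\fn\fn'$ as $\fd_1\fd_2$, with $\fd_1\mid\fn$ and
$\fd_2$ prime to $\fn$. The factors of $\fd_2$ are large, so for given $\fn$
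the probability that $\fd_2\mid\fn'$ is at most $\Nm\fd_2^{-3/4}$. By Lemma
\ref{Lexc}, the probabilities in the definition of a good box, weighted by
$|B|$, have sum $O(X\exp(-c'\ell^3))$. Now apply Markov's inequality.
\end{proof}

\subsection*{Random presentations}
The elements $y_s$ are far from unique, and we choose them at random. Let $P$
be the set of primes in $\cP$ of norm $\le X$. Start from one fixed system of
elements $\gamma_i$, $\sigma_s$, $\tau_\fq$. For each $v\in\Sigma\cup P$, move
the chosen place by a Haar random $h_v\in G_F$. This replaces $\sigma_s$ by
$h_{v(s)}\sigma_sh_{v(s)}^{-1}$, and $\tau_\fq$ by
$(h_\fq\tau_\fq h_\fq^{-1})^{1/\kappa(h_\fq)}$. Multiply each $\gamma_i$ by a
Haar random element of $\Gal(\overline F/F(\varnothing))$. Then take each $y_s$
Haar random in $\pi_P^{-1}(\sigma_s)$. All these choices are made
independently.

For $S\subseteq P$ we write $y|_S$ for the image of $y$ under the projection
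$\cF_P\to\cF_S$ that kills the other $x_\fq$. The kernel of $\cG_P\to\cG_S$ is
normally generated by the corresponding $\tau_\fq$, so $R_P$ maps onto $R_S$.
Hence $y_s|_S$ is Haar random in $\pi_S^{-1}(\sigma_s)$. A function on $\cF_S$
is regarded as a function on every larger $\cF_{S'}$ by means of the
projection.

\subsection*{Varying one prime}
Let $S\subseteq P$ have at most $2C_1\ell$ elements, and suppose that their
product has norm $\le X^2$ and no exceptional divisor. Let $I\subseteq P$ be a
cell. Let $f_0:\cF_S\to H_0$ be a surjection onto a $p$-group of bounded
order, and let $A$ be an $H_0$-module of bounded $p$-power order, generated by
one element $a$. For $\fq\in I\setminus S$, let $c_\fq$ be the $A$-valued
cocycle on $\cF_{S\cup\{\fq\}}$ that sends $x_\fq$ to $a$ and the other
generators to $0$. Put $\xi_\fq=(c_\fq(y_s))_{s\in\cJ_S}$.

\begin{prop}\label{Pone}
For $\fq$ uniform in $I\setminus S$, the joint distribution of $\xi_\fq$,
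$f_0(y_\fq)$ and $(f_0(y_s))_{s\in\cJ_S}$ is close to the one in which the
three are independent and the first two are uniform on $A^{\cJ_S}$ and $H_0$.
\end{prop}

\begin{proof}
Put $T=\Sigma\cup S$. We condition throughout on the images of the $\gamma_i$
and of the $h_v$ $(v\in T)$ in $\Gal(F(S)(\mu_p)/F)$, and on the $y_s|_S$ for
$s\in\cJ_S$. These data determine $\pi_S$ and the $f_0(y_s)$, and they are
independent of the $h_\fq$ with $\fq\notin S$. Write
$H_0/f_0(R_S)=\Gal(K/F)$ and $K'=K(\mu_{p|A|})$. Then
$\Gal(K'/F)=Q\times\Delta$, where $Q=\Gal(K'/F(\mu_p))$ is a $p$-group and
$\Delta\simeq\Gal(F(\mu_p)/F)\neq1$.

Let $\sigma\in Q$ be the image of $\sigma_\fq$. Given $\sigma$, the element
$f_0(y_\fq)$ is uniform in the fibre over $\sigma|_K$ and independent of
$\xi_\fq$. So it suffices to show that the distribution of $(\sigma,\xi_\fq)$
is close to uniform on $Q\times A^{\cJ_S}$. In the first two steps we also fix
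$\fq$ and $h_\fq$.

\emph{Changing the preimages.}
Let $\cX_\fq$ be the normal closure of $x_\fq$ in $\cF_{S\cup\{\fq\}}$. On
$\cX_\fq$ the cocycle $c_\fq$ is an equivariant homomorphism onto $A$. The
conditional distribution is unchanged if we multiply the $y_s$ by independent
Haar random elements of $R_{S\cup\{\fq\}}\cap\cX_\fq$. This normal subgroup
contains $[R_{S\cup\{\fq\}},\cX_\fq]$ and
$y_\fq x_\fq y_\fq^{-1}x_\fq^{-\Nm\fq}$. Its image under $c_\fq$ is therefore
a submodule containing $(f_0(\rho)-1)A$ for $\rho\in R_S$, as well as
$(f_0(y_\fq)-\Nm\fq)a$. Thus, for each $\sigma$, we may replace $A$ by its
largest quotient on which $R_S$ acts trivially and in which
$\sigma a=\kappa(\sigma)a$. From now on $A$ denotes this quotient; it is a
$\Gal(K/F)$-module.

\emph{Changing the places.}
For $b=((b_i),(b_v))\in A^d\times A^T$, let $e_b$ be the cocycle on $\cF_S$
with $e_b(x_i)=b_i$ for $i\le d$ and $e_b(x_s)=(x_s-1)b_s$ for $s\in S$. Define
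$$M:A^d\times A^T\to A^{\cJ_S},\qquad M(b)_s=e_b(y_s)-(y_s-1)b_{v(s)}.$$
This map depends only on $\sigma$ and the conditioned data. Take independent
Haar random $u_i,u_v\in\cX_\fq$. Their images are Haar random in
$\ker(\cG_{S\cup\{\fq\}}\to\cG_S)$. Hence the conditional distribution is
unchanged if we pass to the free generators $u_ix_i$, $u_sx_su_s^{-1}$,
$x_\fq$ and to the preimages $u_{v(s)}y_su_{v(s)}^{-1}$. Put
$b_i=-c_\fq(u_i)$ and $b_v=c_\fq(u_v)$. For any cocycle $c'$ and any
$u\in\cX_\fq$ we have $c'(uzu^{-1})=c'(z)-(z-1)c'(u)$. It follows that the
cocycle belonging to the new generators is $c_\fq+e_b$, and that $\xi_\fq$ is
replaced by $\xi_\fq+M(b)$. Since $b$ is uniform, it remains to study the
class $[\xi_\fq]$ in $\coker M$.

\emph{Duality.}
By Prop.~\ref{PKoch}, applied to $A\rtimes\Gal(K/F)$, an element of $\ker M$
is the same as a cocycle of $\cG_S$ together with elements $b_v$ $(v\in T)$
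whose coboundaries are its local restrictions. So
$$|\ker M|=|H^1_{T,0}(A)|\,\frac{|A|}{|H^0(F,A)|}\prod_{v\in T}|H^0(F_v,A)|.$$
By \eqref{Ed} we have $|\coker M|=|\ker M|\,|A|^{r_1+r_2-1}$. As $\Delta$ has
no nonzero fixed point on $A^*$, Prop.~\ref{Pdual}(1) gives
\begin{equation}\label{Ecoker}
|\coker M|=|H^1_T(A^*)|.
\end{equation}
Let $\theta_\fq$ be the character $\lambda\mapsto\lambda(\sigma_\fq)(a)$ of
$H^1_T(A^*)$. We claim that for every outcome of the random choices, and for
distinct $\fq,\fq'$ with the same $\sigma$,
\begin{equation}\label{Epair}
[\xi_\fq]=[\xi_{\fq'}]\iff\theta_\fq=\theta_{\fq'}.
\end{equation}
Indeed, $\xi_\fq-\xi_{\fq'}=-M(b)$ says that the cocycle $c_\fq-c_{\fq'}+e_b$
agrees with the coboundary of $b_v$ on the local generators at each $v\in T$.
By Prop.~\ref{PKoch} it then descends to $\cG_{S\cup\{\fq,\fq'\}}$, and its
class is of the kind described in Prop.~\ref{Pdual}(2). Conversely, comparing
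values on the generators shows that each cocycle of that kind has this form.
This proves \eqref{Epair}.

\emph{Equidistribution.}
Because of the action of $\Delta$ we have $H^1(K'/F,A^*)=0$. So $H^1_T(A^*)$
embeds in $\Hom(G_{K'},A^*)$. Let $E/K'$ be the abelian extension cut out by
these homomorphisms. The character $\theta_\fq$ depends only on the image of
$\sigma_\fq$ in $\Gal(E/F)$. Multiplying that image by $g\in\Gal(E/K')$
multiplies $\theta_\fq$ by $\lambda\mapsto\lambda(g)(a)$. Every character of
$H^1_T(A^*)$ arises in this way. Otherwise some $\lambda\neq0$ would map
$G_{K'}$ to a submodule of $A^*$ that kills $a$, and hence kills $A$.

The field $E$ is unramified at the finite primes outside $T$, and it has
degree $(\log X)^{O(1)}$ by \eqref{Ecoker}. Since $\Gal(E/K')$ is abelian of
bounded index and exponent, each irreducible character of $\Gal(E/F)$ factors
through a quotient of bounded order. We take $D$ at least this bound. Then
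\eqref{Echi} holds for all nontrivial irreducible characters. By
orthogonality, the distribution of $\sigma_\fq$, for random $\fq$ and $h_\fq$,
is close to uniform on $\Gal(E/F(\mu_p))$. The $h_\fq$ are independent and
$1/|I|$ is negligible. By Chebyshev's inequality, the same is therefore true
with only $\fq$ varying, for all outcomes of the random choices outside a set
of negligible measure. For such an outcome the distribution of $\sigma$ is
close to uniform, and so is that of $\theta_\fq$ given $\sigma$. By
\eqref{Ecoker} and \eqref{Epair}, so is that of $[\xi_\fq]$ given $\sigma$.
\end{proof}

\subsection*{Varying several primes}
Let $B$ be a good box. Its \emph{positions} are the pairs $(v,i)$, the primes
dividing $\fn_0$, and its cells. Their set $\cJ$ is identified with $\cJ_\fn$
for each $\fn\in B$, where we write $\fn$ also for its set of prime factors.
An \emph{assignment} $f$ consists of elements $g_1,\dots,g_d\in G$ and of an
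element $g_s\in G$ for each prime dividing $\fn_0$ and each cell. It defines
a homomorphism $f:\cF_\fn\to G$ for every $\fn\in B$. For uniform $\fn\in B$ we
obtain a random vector
$$Y=(f(y_s))_{s\in\cJ}\in G^\cJ.$$
Call an element of $G$ \emph{frequent} if it is assigned to more than $|G|$
cells. Let $N_1$ be the normal closure of the frequent elements, and let $\cA$
be the set of cells $s$ with $g_s\in N_1$.

\begin{prop}\label{Pmany}
If $f$ is surjective, then the distribution of $Y$ is close to its translate
by any element of $\prod_{s\in\cA}G\times\prod_{s\notin\cA}N_1$, uniformly in
$B$ and $f$.
\end{prop}

\begin{proof}
Let $N_1\supseteq N_2\supseteq\cdots$ be the lower central series, let
$N_0=G$, and put $\Pi_m=\prod_{s\in\cA}N_{m-1}\times\prod_{s\notin\cA}N_m$. By
descending induction it suffices to show, for each $m\geq1$, that the
distribution of $Y\bmod\Pi_{m+1}$ is close to its translates by $\Pi_m$. As
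$|\cJ|\ll\ell$, we may treat one position and one generator at a time. If $c_0$
is the nilpotency class of $G$, only $m\le c_0+1$ matters, and
$c_0+1\le|G|$. So each frequent element survives the removal of $m$ cells.
Passing to the Frattini quotient, we see that $G$ is still generated after any
$m$ cells of $\cA$ have been removed from the assignment.

Suppose first that $m=1$. Take $j\in\cA$, and fix the primes in the other
cells; except with probability $\le\eta$ they give a set $S$ to which
Prop.~\ref{Pone} applies. Let $H_0=G/N_2$, let $f_0$ be the restriction of $f$
to $\cF_S$, and let $A\subseteq N_1/N_2$ be the submodule generated by
$a=g_j$. Then $f(y)\equiv c_\fq(y)f_0(y)\bmod N_2$. Prop.~\ref{Pone} gives the
required invariance under $G$ at the position $j$, and under $A$ at every
other position. As $j$ varies, these modules generate $N_1/N_2$.

Now let $m\ge2$, and let $r$ be a position. It is enough to translate at $r$
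by an iterated commutator $\nu$ of conjugates of the $g_j$ $(j\in U)$. Here
$U\not\ni r$ is a set of cells carrying frequent elements, with $|U|=m-1$ if
$r\in\cA$ and $|U|=m$ otherwise. Put $J=U\cup\{r\}$ in the first case and
$J=U$ in the second, so that $|J|=m$. We use Lemma \ref{Lcomm} with the
generators $x_{\fq_j}$, $j\in J$. By the first paragraph, the conjugating
elements in $\nu$ are images of words in the fixed generators.

Define $Y''\in\Pi_m/\Pi_{m+1}$ by
$$Y''_s=\begin{cases}
f((y_s)_{J\setminus\{s\}})\bmod N_m&\text{if }s\in J,\\
f((y_s)_J)\bmod N_{m+1}&\text{if }s\notin\cA,\\
1&\text{otherwise.}\end{cases}$$
It takes values in an abelian group. Let $\beta$ be the list of all
$f((y_s)_{U'})$ for which $U'\cup\{s\}$ does not contain $J$. By Lemma
\ref{Lcomm}(1), and since $N_{m-1}/N_m$ is central in $N_1/N_m$, we have
$Y\equiv Y'Y''\bmod\Pi_{m+1}$, where $Y'$ is a function of $\beta$. Both
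$\beta$ and $Y''$ take $(\log X)^{O(1)}$ values. By Fourier inversion it
suffices to show that
\begin{equation}\label{Ecorr}
\EE\big[1_{\beta=\beta_0}\,\chi(Y'')\big]
\end{equation}
is negligible for every $\beta_0$ and every character $\chi=\prod\chi_s$ with
$\chi_r(\nu)\ne1$.

Fix for the moment the random choices and the primes outside $J$. Each entry
of $\beta$ is then independent of at least one of the primes $\fq_j$,
$j\in J$. So $1_{\beta=\beta_0}$ is a product of $m$ functions bounded by $1$,
the $j$th of which does not depend on $\fq_j$. We remove these by $m$
applications of the Cauchy--Schwarz inequality (see \cite[App.~B]{GT}), and
then apply H\"older's inequality to the remaining averages. This bounds the
$2^m$th power of the absolute value of \eqref{Ecorr} by $\EE\,\Theta$, where
$$\Theta=\prod_{\varepsilon\in\{0,1\}^J}
  \chi\big(Y''((\fq_j^{\varepsilon_j})_{j\in J})\big)^{(-1)^{|\varepsilon|}}$$
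and the $\fq_j^0,\fq_j^1$ are independent and uniform in the $j$th cell.

Choose $i\in U$, put $\fq=\fq_i^0$, and fix the set $S$ of all the other
primes involved. Outside an event of negligible probability, the primes are
distinct and $S$ satisfies the hypotheses of Prop.~\ref{Pone}. Collecting
factors, we write $\Theta=\Theta_\fq(y_\fq)\prod_{s\in\cJ_S}\Theta_s(y_s)$.
There are $3^m$ homomorphisms $\cF_{S\cup\{\fq\}}\to G$ that agree with $f$ on
the fixed generators and, for each $j\in J$, send at most one of
$x_{\fq_j^0},x_{\fq_j^1}$ to $g_j$ and the rest to $1$. Each of the functions
$\Theta_\fq,\Theta_s$ factors through their product. Let $H_0$ be the image of
$\cF_S$ in $G^{3^m}$, let $A$ be the abelianization of the image of $\cX_\fq$,
and let $a$ be the class of $x_\fq$. These objects have bounded size and do
not depend on $\fq$. By construction $\Theta_\fq(y)$ depends only on $f_0(y)$.
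By Lemma \ref{Lcomm}(2), $\Theta_s(y)$ depends only on
$y\bmod[\cX_\fq,\cX_\fq]$, and hence only on $c_\fq(y)$ and $f_0(y)$.

Let $w\in\cX_\fq$ be the commutator in conjugates of the $x_{\fq_j^0}$
$(j\in U)$ that corresponds to $\nu$. If $r\in J$, let $y_r$ stand for
$y_{\fq_r^0}$. By Prop.~\ref{Pone}, replacing $y_r$ by $y_rw$ changes
$\EE\,\Theta$ negligibly. On the other hand, by Lemma \ref{Lcomm}(3) it
multiplies the factor of $\Theta_r$ at $\varepsilon=0$ by $\chi_r(\nu)$. The
other factors of $\Theta_r$ do not change, because $w$ is killed there. As
$\chi_r(\nu)\neq1$ is a root of unity of bounded order, $\EE\,\Theta$ is
negligible.
\end{proof}

\section{Counting $p$-Extensions}

Let $N\ne1$ be a normal subgroup of the finite $p$-group $G$, and let
$\psi:\cG_\varnothing\to G/N$ be a surjection. For each $v\in\Sigma$ let
$\cL_v$ be a set of homomorphisms $D_v\to G$ that is stable under conjugation.
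Let $W\subseteq(N\setminus\{1\})\times G$ have the following properties:
\begin{enumerate}
\item[(i)] $W$ is stable under simultaneous conjugation, and under
$(g,y)\mapsto(g^u,y)$ for $u\in\Z_p^\times$;
\item[(ii)] the first coordinates of its elements generate $N$;
\item[(iii)] if $(g,y)\in W$ and $yN=\psi(\sigma_\fq)$ with $\fq\in\cP$, then
$ygy^{-1}=g^{\Nm\fq}$.
\end{enumerate}
For $\varphi:G_F\to G$, let $\fn(\varphi)$ be the product of the ramified
primes outside $\Sigma$. We call $\varphi$ \emph{admissible} if it is a
surjective lift of $\psi$, if $\varphi|_{D_v}\in\cL_v$ for $v\in\Sigma$, and if
$(\varphi(\tau_\fq),\varphi(\sigma_\fq))\in W$ for $\fq\mid\fn(\varphi)$. This
does not depend on the random choices. Put
$$m_v=\frac{\#\{\rho\in\cL_v\text{ lifting }\psi|_{D_v}\}}{|N|^{n_v}},\qquad
m(\fq)=\frac{\#\{(g,y)\in W:yN=\psi(\sigma_\fq)\}}{|N|},$$
$$\mathcal M(X)=\sum_{\Nm\fn\le X}\ \prod_{\fq\mid\fn}m(\fq),\qquad
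b=\frac{|W|}{|G|\,[F(\mu_p):F]}.$$
With $m(\fq)=0$ outside $\cP$, the function $m$ is Frobenian with mean $b>0$.
Delange's Tauberian theorem therefore gives
$\mathcal M(X)\asymp X(\log X)^{b-1}$.

\begin{prop}\label{Pcount}
The number of admissible $\varphi$ with $\Nm\fn(\varphi)\le X$ is
$$\Big(|N|^d\prod_{v\in\Sigma}m_v+o(1)\Big)\mathcal M(X).$$
For all but $o(\mathcal M(X))$ of them, the $\varphi(\tau_\fq)$ generate $N$ as
a normal subgroup.
\end{prop}

\begin{proof}
For a good box $B$, consider the assignments $f$ with $g_i\in\psi(\gamma_i)$
for $i\le d$ and $g_s\in N\setminus\{1\}$ for the other $s$. For these,
$Y_sN=\psi(\sigma_s)$. Let $p_f$ be the probability that $(g_s,Y_s)\in W$ for
all primes and cells $s$, and that $(Y_{v,i})_i$ defines an element of $\cL_v$
for all $v\in\Sigma$. Let $p'_f$ be the same probability after $Y$ has been
multiplied by an independent uniform element of $N^\cJ$. By Prop.~\ref{PKoch},
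property (iii) and Lemma \ref{Lbox}, the number we want is
$$\sum_B|B|\sum_{f\text{ surjective}}p_f+O(X/\log X).$$
From the definitions and Lemma \ref{Lbox} we also get
$$\sum_B|B|\sum_fp'_f=|N|^d\prod_{v\in\Sigma}m_v\cdot\mathcal M(X)+O(X/\log X).$$
Each box has $(\log X)^{O(1)}$ assignments. If $N_1=N$, then $f$ is surjective
onto the Frattini quotient, hence onto $G$, and $p_f-p_f'$ is negligible by
Prop.~\ref{Pmany}. Both claims will follow once we show that the assignments
with a given $N_1\ne N$ contribute $o(\mathcal M(X))$ to each of the two sums.

Put $w(g)=\#\{y:(g,y)\in W\}/|G|$, and drop the conditions at the positions
outside $\cA$. Up to a negligible error, $p_f$ (for surjective $f$) and $p_f'$
are at most $\prod_{s\in\cA}w(g_s)$. For $p_f$ this follows from
Prop.~\ref{Pmany}, and for $p'_f$ from Chebotarev's theorem for the fixed field
of $\ker\psi$. At most $|G|^2$ cells carry an element outside $N_1$. So for
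$0<\vartheta<1$ the contribution is at most
$$|N|^d\vartheta^{-|G|^2}\sum_{\Nm\fn\le X}\ \prod_{\fq\mid\fn}h(\fq)+O(X/\log X),$$
where $h(\fq)=|N|$ for small $\fq$, and
$h(\fq)=\sum_{g\in N_1}w(g)+\vartheta|N|$ for large $\fq$. By (ii) we can fix
$\vartheta$ so that the latter value is less than $|W|/|G|$. The standard bound
for nonnegative multiplicative functions \cite[Thm.~01]{HT} shows that the sum
is
$$\ll\frac X{\log X}\exp\Big(\sum_{\fq\in P}\frac{h(\fq)}{\Nm\fq}\Big)
  \ll X(\log X)^{b'-1}\ell^{O(1)}$$
for some $b'<b$, as required.
\end{proof}

\section{The Leopoldt Defect}

Let $G$ be a finite $p$-group with a normal subgroup $N\neq1$ and an
identification $G/N=\Gal(F_k/F)$, where $\mu_{|N|}\subset F_k(\mu_p)$. Let
$\psi:G_F\to G/N$ be the natural map, and let $\Phi(X)$ be the set of
surjective lifts $\varphi:G_F\to G$ of $\psi$ with $\Nm\fn(\varphi)\le X$.
Through $G/N\simeq\Gal(F_k(\mu_p)/F(\mu_p))$, the cyclotomic character defines
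a map $\kappa:G\to(\Z/|N|)^\times$, and
$\kappa(\varphi(\sigma_\fq))\equiv\Nm\fq$ for $\fq\in\cP$. Take
$$W=\{(g,y):\ 1\ne g\in N,\ ygy^{-1}=g^{\kappa(y)}\},$$
and let $\cL_v$ consist of all homomorphisms. Then (i)--(iii) hold, and every
surjective lift is admissible. If there is a lift at all, then all $m_v$ are
positive, and Prop.~\ref{Pcount} gives
\begin{equation}\label{EPhi}
|\Phi(X)|\asymp\mathcal M(X)\asymp X(\log X)^{b-1}.
\end{equation}

\begin{prop}\label{PH1}
Let $V$ be a simple $\Q_p[G]$-module on which $N$ acts nontrivially, and let
$V_\varphi$ be the Galois module it defines by means of $\varphi$. Then
$\dim H^1(F,V_\varphi)\le r_2\dim V$ for all but $o(\mathcal M(X))$ of the
$\varphi\in\Phi(X)$.
\end{prop}

\begin{proof}
Put $\epsilon=\dim_{\Q_p}\End_GV$ and $r=r_2\dim V/\epsilon$, which is an
integer. Put $\cV=V^{r+1}$ and $e=\dim\cV$. Suppose that the inequality fails
for $\varphi$, and let $L$ be the fixed field of $\ker\varphi$. Then
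$H^1(F,V_\varphi)=\Hom_G(G_L^{\mathrm{ab}},V)$ has dimension at least $r+1$
over the division algebra $\End_GV$. Hence $\varphi$ lifts to a surjection
$\widetilde\varphi:G_F\to\Gamma$, where
$$1\to\Lambda\to\Gamma\to G\to1$$
is an extension of $G$ by a $\Z_p[G]$-lattice $\Lambda$ in $\cV$. There are
finitely many such lattices up to isomorphism, by the Jordan--Zassenhaus
theorem, and each $H^2(G,\Lambda)$ is finite. So we may fix $\Gamma$.

\emph{The finite quotients.}
Let $\tN$ be the subgroup of $\Gamma$ generated by the elements of finite order
that lie over $N$. Since $\Z_p$-extensions are unramified outside $p$, the
$\widetilde\varphi(\tau_\fq)$ have finite order and lie in $\tN$, and
$\fn(\widetilde\varphi)=\fn(\varphi)$. By the last claim of Prop.~\ref{Pcount}
we may assume that $\tN$ maps onto $N$. Then $\Lambda_0=\tN\cap\Lambda$
contains $(g-1)\Lambda$ for all $g\in N$. As $\cV^N=0$, it has finite index in
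$\Lambda$. Thus $\Gamma/\tN$ is finite, and there are finitely many
possibilities for the induced surjection
$\widetilde\psi:\cG_\varnothing\to\Gamma/\tN$. We fix one of them as well.

For $j\ge1$ put $\Gamma_j=\Gamma/p^j\Lambda_0$ and $\tN_j=\tN/p^j\Lambda_0$,
so that $|\tN_j|=|N|p^{je}$. We apply Prop.~\ref{Pcount} to $\Gamma_j$,
$\tN_j$ and $\widetilde\psi$. For $v\in\Sigma$ we allow the homomorphisms
$D_v\to\Gamma_j$ that lift to $\Gamma$. For $W$ we take the image $\tW_j$ in
$\Gamma_j\times\Gamma_j$ of
$$\tW=\{(g,y)\in\tN\times\Gamma:\ g\ne1\text{ has finite order},\
  ygy^{-1}=g^{\kappa(y)}\}.$$
This makes sense because an element of finite order has the same order as its
image in $N$. Properties (i)--(iii) hold, for (ii) because $y=1$ is allowed.
The reduction of $\widetilde\varphi$ is admissible.

\emph{The local factors.}
The lifts to $\Gamma$ of a given homomorphism $D_v\to\Gamma/\Lambda_0$, if
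there are any, form a torsor under the group of cocycles $Z^1(D_v,\Lambda_0)$.
We have $H^2(F_v,\cV)=0$ by local duality, since $G_{F_v}$ acts on $\cV$
through a finite group and on $\Q_p(1)$ through an infinite one. By the local
Euler characteristic formula, $Z^1(D_v,\Lambda_0)$ is therefore free over
$\Z_p$ of rank $e(1+[F_v:\Q_p])$. So these lifts have at most
$p^{je(1+[F_v:\Q_p])}$ images in $\Gamma_j$.

Let $\fq\in\cP$. A pair in $\tW$ with $y\tN=\widetilde\psi(\sigma_\fq)$ defines
a homomorphism $D_\fq\to\Gamma$, and it maps to a pair in $W$ that is counted
by $m(\fq)$. The latter pair determines the homomorphism modulo $\Lambda_0$.
Marking the quantities for $\Gamma_j$ by a tilde, we conclude that
$\widetilde m(\fq)\le m(\fq)$. In the same way
$$\widetilde m_v\ll p^{je(1+[F_v:\Q_p]-n_v)}=p^{-je\iota_v}\qquad(v\in\Sigma),$$
with a constant independent of $j$. Since $d-\sum_v\iota_v=1+r_2$,
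Prop.~\ref{Pcount} shows that, for fixed $j$, the number of admissible
homomorphisms to $\Gamma_j$ with $\Nm\fn\le X$ is at most
\begin{equation}\label{Eupper}
\big(Cp^{je(1+r_2)}+o(1)\big)\mathcal M(X),
\end{equation}
where $C$ does not depend on $j$.

\emph{The automorphisms.}
As $H^2(G,\cV)=0$, we can embed $\Gamma$ in $\Lambda_1\rtimes G$ for some
lattice $\Lambda_1\supseteq\Lambda$. Choose $j_0\ge1$ with
$p^{j_0}\Lambda_1\subseteq\Lambda_0$. For $\alpha\in p^{j_0}\End_G\Lambda_1$
and $u\in p^{j_0}\Lambda_1$, the map
$$(t,g)\mapsto(t+\alpha t+(g-1)u,\ g)$$
is an automorphism of $\Lambda_1\rtimes G$ that preserves each coset of
$\Lambda_0$. It induces an automorphism of $\Gamma_j$, and composing with it
preserves admissibility. Suppose that $(\alpha,u)$ and $(\alpha',u')$ induce
the same automorphism of $\Gamma_j$. Restricting to $\Lambda$, we find
$(\alpha-\alpha')\Lambda_1\subseteq p^{j-j_0}\Lambda_1$. Then
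$(g-1)(u-u')\in p^{j-j_0}\Lambda_1$ for all $g\in G$, and summing over $g$
gives $|G|(u-u')\in p^{j-j_0}\Lambda_1$. We therefore obtain
$\gg p^{j(e+(r+1)^2\epsilon)}$ distinct automorphisms.

Since $\widetilde\varphi$ is surjective, each of our $\varphi$ gives rise to
that many admissible homomorphisms to $\Gamma_j$, all lifting $\varphi$. Now
$r_2e=r(r+1)\epsilon$. Comparing with \eqref{Eupper}, we see that the number of
these $\varphi$, divided by $\mathcal M(X)$, has upper limit
$O(p^{-j(r+1)\epsilon})$ as $X\to\infty$. Since $j$ is arbitrary, the limit is
$0$.
\end{proof}

We can now prove the result announced in the Introduction.

\begin{theorem}\label{T1}
Let $p$ be a prime, $F$ a number field not containing $\mu_p$, and $G$ a
nontrivial finite $p$-group. Order the normal extensions $L/F$ with group $G$
by the norm of the product of the ramified primes. Then
\begin{enumerate}
\item the proportion of the $L$ with $\delta(L)=\delta(L\cap F_\infty)$ tends
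to $1$;
\item among the infinitely many $L$ with $L\cap F_\infty=F$, the proportion
with $\delta(L)=\delta(F)$ tends to $1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $k$ with $p^k\ge|G|$ and $\mu_{|G|}\subset F_k(\mu_p)$, so that
$L\cap F_\infty\subseteq F_k$. Each $L$ corresponds to
$|\operatorname{Aut}G|$ surjections $\varphi:G_F\to G$. We sort these
according to the image $G^+$ of $(\varphi,\psi)$ in $G\times\Gal(F_k/F)$. Let
$N$ be the kernel of $G^+\to\Gal(F_k/F)$. If $N=1$, then $L\subset F_\infty$
and there is nothing to prove. Otherwise the surjections belonging to $G^+$
form one of the families $\Phi$ considered above. The fields in (2) make up
the family $G^+=G\times\Gal(F_k/F)$; here all $m_v$ are positive, so that it
is infinite. The product of all ramified primes differs from $\fn(\varphi)$ by
a factor of bounded norm. By \eqref{EPhi}, this difference does not affect
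sets of density zero. So it suffices to prove the equality in (1) for almost
all members of each family.

Put $L^+=LF_k$. By class field theory,
$\dim H^1(K,\Q_p)=1+r_2(K)+\delta(K)$ for every number field $K$. Since $p$ is
odd, $r_2(L^+)=r_2|G^+|$ and $r_2(F_k)=r_2|G^+/N|$. Shapiro's lemma now gives
$$\delta(L^+)-\delta(F_k)=\sum_V\big(\dim H^1(F,V)-r_2\dim V\big),$$
where $V$ runs, with multiplicity, through the simple constituents of
$\Q_p[G^+]$ on which $N$ acts nontrivially. By Prop.~\ref{PH1} the right side
is $\le0$ for almost all $L$. The Leopoldt kernel of a subfield of $L^+$
consists of the invariants of the corresponding subgroup in the Leopoldt
kernel of $L^+$. Hence $N$ acts trivially on the Leopoldt kernel of $L^+$, and
so on that of $L$. The fixed field of $N$ in $L$ is $L\cap F_\infty$, and
therefore $\delta(L)=\delta(L\cap F_\infty)$.
\end{proof}

\begin{cor}\label{C1}
Suppose that $F$ is abelian over $\Q$ or over an imaginary quadratic field,
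and that $\mu_p\not\subset F$. Then Leopoldt's conjecture at $p$ holds for
$100\%$ of the $G$-extensions of $F$, for every finite $p$-group $G$. In
particular, for odd $p$, the $p$-adic regulator of almost every $G$-extension
of $\Q$ is nonzero.
\end{cor}

\begin{proof}
The field $L\cap F_\infty$ is covered by the theorem of Ax and Brumer.
\end{proof}

\begin{cor}
If $G$ has exponent $p$, then Theorem \ref{T1} and Cor.~\ref{C1} also hold when
the fields are ordered by discriminant.
\end{cor}

\begin{proof}
Up to a bounded factor, the norm of the discriminant of $L/F$ equals
$\Nm\fn(\varphi)^{|G|(1-1/p)}$. Now use \eqref{EPhi} again.
\end{proof}

\begin{rem}
The case $\mu_p\subset F$, which includes $p=2$, is not covered. There the
reciprocity law ties $\xi_\fq$ to the Frobenius element of $\fq$, and the proof
of Prop.~\ref{Pone} breaks down. Nor does the argument give a rate of
convergence, because $j$ is fixed before $X$ tends to infinity.
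\end{rem}

\end{document}
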